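# Small-Value Parallel Repetition With Entangled Provers at the Optimal Rate

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how quickly the value of a two-prover game decays under parallel repetition when the provers share entanglement. We first show that if a projection game has entangled value $v$, then its $n$-fold repetition has entangled value at most $(18v)^{n/2}$, whatever the question distribution and the alphabets. The exponent $1/2$ is best possible. The proof rounds a multiplicative relaxation of the game with only a constant-factor loss, using a shared state built from the differentiation operator on the half-line. We also show that the same relaxation gives the *exact* exponential rate of every agreement game, with or without entanglement. As an illustration, we prove that the symmetric odd cycle game on $m$ vertices has classical rate $\cos^2\{\pi/(2m+2)\}$.

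## 1 Introduction

Parallel repetition is the standard way to reduce the error of a two-prover proof system without adding rounds. It is most often applied to *projection games*, in which one prover's answer determines the only acceptable answer of the other. The classical value of such a game decays exponentially, at a rate that does not depend on the alphabets (Raz, 1998; Rao, 2011). Dinur and Steurer (2014) showed that the rate also improves when the value $v$ is already small: $n$ repetitions have value at most $(4v)^{n/4}$. They used their theorem to obtain the tight NP-hardness of approximating set cover.

Less is known when the provers share entanglement. Dinur, Steurer and Vidick (2015) proved that a projection game of entangled value $v$ has repeated value at most $\{1-c(1-v)^{12}\}^{n/2}$, for an absolute constant $c>0$. The base of this bound does not tend to zero with $v$. This leaves the problem of finding the true worst-case rate for entangled games of small value. A related problem is to find the exact rate of a given game, since the standard relaxations locate it only up to constant factors in the exponent.

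This paper solves the first problem up to an absolute constant in the base, and solves the second for agreement games. Our contributions are as follows.

1. We show in Theorem 2 that $n$ repetitions of a projection game of entangled value $v$ have entangled value at most $(18v)^{n/2}$. For an arbitrary game in which each answer of the first prover is compatible with at most $\ell$ answers of the second, the bound is $(18\ell v)^{n/2}$. An example of Feige shows that the exponent is optimal.

2. We obtain this from a rounding theorem (Theorem 1) that converts a solution of a multiplicative relaxation into an entangled strategy. It loses a constant factor, whereas Cheeger-type rounding loses a power of the value.

3. We show in Theorem 3 that the relaxation equals the exponential rate of every agreement game, a class that includes all lazy unique games. In the classical case the rate is the value of an explicit semidefinite program.

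### 1.1 Notation and the Odd Cycle Game

A game $G$ has finite question and answer sets. A referee draws questions $(x,y)\sim\mu$ and sends $x$ to Alice and $y$ to Bob. They reply with $a$ and $b$, and win if $\pi(a,b\mid x,y)=1$, where $\pi$ takes values in $\{0,1\}$. We assume that every $y$ has positive probability. The *list size* of the game is
$$
\ell(G)=\max_{x,y,a}\sum_b\pi(a,b\mid x,y),
$$
and $G$ is a *projection game* if $\ell(G)\le1$. In the product $G\otimes H$, questions for the two games are drawn independently and the provers must win both.

We write $\|\cdot\|_p$ for the Schatten $p$-norm and $\preceq$ for the positive semidefinite order. A *sub-measurement* is a family of matrices $A^a\succeq0$ with $\sum_aA^a\preceq I$. Dropping an answer index means summing over it, so that $A_x=\sum_aA_x^a$.

An entangled strategy consists of a square matrix $\Psi$ with $\|\Psi\|_2=1$ and sub-measurements $(A_x^a)_a$ and $(B_y^b)_b$. It produces the answers $(a,b)$ with probability
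$$
\operatorname{tr}(B_y^b\,\Psi A_x^a\Psi^\dagger).
$$
This is the usual tensor-product model, with the shared state written as a matrix and Alice's operators transposed. The entangled value $\omega^*(G)$ is the supremum of the winning probability over all finite dimensions. The classical value is $\omega(G)$. Both are supermultiplicative, so the *rates*
$$
\omega_\infty(G)=\lim_n\omega(G^{\otimes n})^{1/n},\qquad
\omega^*_\infty(G)=\lim_n\omega^*(G^{\otimes n})^{1/n}
$$
exist.

Each projection game $G$ has an associated *agreement game* $G^{\rm sym}$. The referee draws $y$, keeps it private, and sends the provers questions $x,x'$ drawn independently from $\mu(\cdot\mid y)$. The answers $a,a'$ win if some $b$ satisfies $\pi(a,b\mid x,y)=\pi(a',b\mid x',y)=1$. Note that $(G^{\rm sym})^{\otimes n}=(G^{\otimes n})^{\rm sym}$.

Our running example is the *symmetric odd cycle game* $O_m$, for odd $m\ge3$. The provers claim that the $m$-cycle is two-colorable. With probability $1/2$ they receive the same uniform vertex and must give it the same color. Otherwise they receive the ends of a uniform edge, in random order, and must give different colors. This is an agreement game: take $y$ uniform on $\mathbb Z_m$ and $x$ uniform on $\{y,y+1\}$, and require $b=a$ if $x=y$ and $b=1-a$ otherwise.

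### 1.2 Related Work

The closest work is the analytic approach of Dinur and Steurer (2014) and its entangled version by Dinur, Steurer and Vidick (2015). Our relaxation is a matrix form of theirs. Its multiplicativity (Lemma 1) is their argument, and the passage to the agreement game also comes from these papers. What is new here is the rounding. The use of multiplicative relaxations for games goes back to Feige and Lovász (1992).

For entangled provers, Cleve et al. (2008) proved perfect repetition for XOR games, and Kempe, Regev and Toner (2010) treated unique games. Information-theoretic methods apply to free games (Chailloux and Scarpa, 2014; Jain et al., 2014), anchored games (Bavarian et al., 2017) and general games (Yuen, 2016). Their bounds weaken as the answer alphabets grow. To our knowledge, no published bound for entangled projection games has an alphabet-independent base that tends to zero with the value.

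Feige, Kindler and O'Donnell (2007) studied the repeated odd cycle game, and Raz (2011) showed that its rate is $1-\Theta(m^{-2})$. Barak et al. (2008) extended Raz's strategy to unique games through a Hellinger-distance relaxation. These strategies use correlated sampling (Holenstein, 2009), and our Lemma 2 is the same device in the entangled form used by Dinur, Steurer and Vidick (2015).

We borrow three further tools: the representation of operators as parts of a shift (Rota, 1960; Lax and Phillips, 1967), the duality theorem for quantum state discrimination (Yuen, Kennedy and Lax, 1975), and the pinching inequality (Hayashi, 2002).

## 2 A Relaxation for Entangled Parallel Repetition

Call a family of matrices $X=(X_x^a)$, of any common finite size, *feasible* if
$$
X_x^a\succeq0\quad\text{and}\quad\|X_x\|_2\le1\qquad\text{for all }x,a.
$$
Define
$$
(GX)_y^b=\mathbb E\Big\{\sum_a\pi(a,b\mid x,y)\,X_x^a\ \Big|\ y\Big\},
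\qquad
Q_G(X)=\mathbb E_y\sum_b\|(GX)_y^b\|_2^2 .
$$
Let $\lambda^*(G)$ be the supremum of $Q_G(X)$ over feasible families. Let $\lambda(G)$ be the supremum over feasible families of diagonal matrices.

A strategy with $\Psi\succeq0$ gives the feasible family $X_x^a=\Psi^{1/2}A_x^a\Psi^{1/2}$, and $X_x=\Psi$ if the measurements are complete. The relaxation therefore allows the shared state to depend on Alice's question. This freedom is what makes it multiplicative. All proofs not given in the main text are in the Supplementary Material.

**Lemma 1 (Properties of the Relaxation).** *For all games $G$ and $H$,*
$$
\omega^*(G)^2\le\lambda^*(G)\qquad\text{and}\qquad\lambda^*(G\otimes H)=\lambda^*(G)\,\lambda^*(H).
$$
*If $G$ is a projection game, then $\omega^*(G^{\rm sym})\le\lambda^*(G)$. The same statements hold for $\omega$ and $\lambda$.*

### 2.1 Rounding With Constant Loss

To use Lemma 1, we must remove the dependence of the state on the question. The next result does so at the cost of a constant factor.

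**Theorem 1 (Rounding).** *Every game satisfies $\lambda^*(G)\le18\,\ell(G)\,\omega^*(G)$.*

Lemma 1 gives $\omega^*(G_1\otimes\cdots\otimes G_n)^2\le\prod_i\lambda^*(G_i)$. Applying Theorem 1 to each factor proves our main result.

**Theorem 2 (Small-Value Parallel Repetition).** *For all games $G_1,\ldots,G_n$,*
$$
\omega^*(G_1\otimes\cdots\otimes G_n)\le\prod_{i=1}^n\big\{18\,\ell(G_i)\,\omega^*(G_i)\big\}^{1/2}.
$$
*In particular, every projection game satisfies $\omega^*(G^{\otimes n})\le\{18\,\omega^*(G)\}^{n/2}$ for every $n\ge1$.*

### 2.2 Why Is Only a Constant Lost?

We describe the two main steps informally.

**One operator for all questions.** The matrices $X_x$ need not commute with each other, and $X_x^a$ need not commute with $X_x$. Cutting the spectrum of $X_x$ into scales would discard the part of $X_x^a$ that connects different scales. We instead send a vector $u$ to the function
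$$
r\longmapsto(2X_x)^{1/2}e^{-rX_x}u,\qquad r>0.
$$
This map is isometric on the range of $X_x$, and it turns $X_x$ into the operator $T=-d/dr$. Since $T$ does not depend on $x$, it can serve as the shared state. Evaluation at $r=0$ recovers the family $X$ exactly.

**Letting Bob optimize.** We do not prescribe Bob's measurement. If his best response has value $v$, then duality yields a single matrix $H\succeq0$, of bounded weight, such that $v(I+H)$ dominates Alice's averaged operator for each of his answers. We use $H$ to split those operators into two parts. One part is small in operator norm and the other is dominated by a matrix of small weight. Each contributes $O(v)$ to $Q_G(X)$.

## 3 Exact Rates for Agreement Games

For a projection game, Lemma 1 and Theorem 1 applied to $G^{\otimes n}$ give
$$
\tfrac1{18}\lambda^*(G)^n\le\omega^*(G^{\otimes n})\le\lambda^*(G)^{n/2}.
$$
For agreement games, the gap between the exponents can be closed.

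Given a map $\sigma$ from Alice's questions to her answers, let $K_\sigma(x,x')$ be the probability, in $G^{\rm sym}$, that the questions are $(x,x')$ and the answers $\sigma(x),\sigma(x')$ win.

**Theorem 3 (Rate of an Agreement Game).** *For every projection game $G$,*
$$
\omega_\infty^*(G^{\rm sym})=\lambda^*(G)\qquad\text{and}\qquad\omega_\infty(G^{\rm sym})=\lambda(G).
$$
*The entangled rate is unchanged if only maximally entangled states are allowed. In the classical case,*
$$
\lambda(G)=\min\Big\{\sum_x\nu(x):\ \operatorname{diag}(\nu)\succeq K_\sigma\ \text{ for every }\sigma\Big\},\tag{1}
$$
*and there is a constant $C_G$ such that, for all $n$,*
$$
\tfrac12(n+1)^{-C_G}\lambda(G)^n\le\omega\big((G^{\rm sym})^{\otimes n}\big)\le\lambda(G)^n.\tag{2}
$$

The classical rate is defined through infinitely many repetitions, yet (1) allows it to be computed to any accuracy.

**Lazy unique games.** Consider a unique game on a weighted graph, in which each edge requires the labels of its ends to be related by a permutation. Its lazy version picks an edge and sends each prover an independent uniform end of it. Equal questions must receive equal answers. This is an agreement game, with $y$ the edge and $b$ the label of one designated end. Theorem 3 thus gives the exact rate of every lazy unique game.

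## 4 Optimality and the Odd Cycle Application

### 4.1 The Exponent Cannot Be Improved

We use the $D$-question version of a game of Feige (1991). In $F_D$, the questions $x,y$ are independent and uniform on $\{1,\ldots,D\}$. Answers lie in $\{1,2\}\times\{1,\ldots,D\}$. The provers win if both answer $(1,x)$ or both answer $(2,y)$. This is a projection game.

In any entangled strategy Bob's answer is independent of $x$, so it equals $(1,x)$ with probability at most $1/D$. Likewise, Alice answers $(2,y)$ with probability at most $1/D$. Hence $\omega^*(F_D)\le2/D$.

In two copies of the game, let Alice answer $((1,x_1),(2,x_1))$ and Bob answer $((1,y_2),(2,y_2))$. They win whenever $x_1=y_2$, so $\omega^*_\infty(F_D)\ge D^{-1/2}$. Taking $D=\lceil2/v\rceil\le3/v$ and using Theorem 2 gives the following.

**Corollary 1 (Worst-Case Rate).** *For every $v\in(0,1]$,*
$$
\sqrt{v/3}\ \le\ \sup\{\omega_\infty^*(G):G\text{ a projection game},\ \omega^*(G)\le v\}\ \le\ \sqrt{18v}.
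$$

### 4.2 The Odd Cycle Game

**Corollary 2 (Rate of the Odd Cycle Game).** *For every odd $m\ge3$,*
$$
\omega_\infty(O_m)=\cos^2\!\Big(\frac{\pi}{2m+2}\Big).
$$

This rate is $1-\pi^2/(4m^2)+O(m^{-3})$, which identifies the constant in Raz's estimate for this game. By (2), its $n$th power gives the repeated value up to a factor polynomial in $n$.

## 5 Discussion

We have shown that the worst-case rate of an entangled projection game of value $v$ is of order $\sqrt v$, and that the relaxation behind this bound is exact for agreement games.

The results have some limitations. The constant $18$ has not been optimized, and Theorem 2 says nothing about projection games of value at least $1/18$. Theorem 3 relies on the symmetry of agreement games. It does not give the classical rate of the CHSH game, or of the version of the odd cycle game in which edges are always presented in the same orientation. Finally, we treat finite-dimensional strategies and their limits, and not the commuting-operator model.

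---

# Supplementary Material

We repeatedly use that $\operatorname{tr}(CC')\ge0$ for $C,C'\succeq0$. For positive semidefinite matrices, this implies
$$
C\preceq C'\ \Longrightarrow\ \|C\|_2\le\|C'\|_2,
\qquad
\sum_b\|C^b\|_2^2\le\Big\|\sum_bC^b\Big\|_2^2.\tag{S1}
$$
We also use strong duality: a strictly feasible semidefinite program with finite value has the same value as its dual, and the dual optimum is attained.

## S1 Proof of Lemma 1

For feasible $X$ we have $\sum_b(GX)_y^b\preceq\ell(G)\,\mathbb E(X_x\mid y)$. By (S1), $\lambda^*(G)\le\ell(G)^2$, so the relaxation is finite.

**Bounds on the values.** Take any strategy. By the polar decomposition, a change of basis on Bob's side makes $\Psi\succeq0$. Put
$$
X_x^a=\Psi^{1/2}A_x^a\Psi^{1/2},\qquad Z_y^b=\Psi^{1/2}B_y^b\Psi^{1/2}.
$$
Both $X_x$ and $Z_y$ are dominated by $\Psi$. By (S1), $X$ is feasible and $\sum_b\|Z_y^b\|_2^2\le1$. The winning probability is
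$$
\mathbb E_y\sum_b\operatorname{tr}\{Z_y^b\,(GX)_y^b\},
$$
which is at most $Q_G(X)^{1/2}$ by Cauchy–Schwarz.

In $G^{\rm sym}$, the same construction gives one feasible family for each prover, say $X$ and $X'$. Since $G$ is a projection game, the indicator of winning is $\sum_b\pi(a,b\mid x,y)\pi(a',b\mid x',y)$. The questions are independent given $y$, so the winning probability is
$$
\mathbb E_y\sum_b\operatorname{tr}\{(GX)_y^b\,(GX')_y^b\}\le\{Q_G(X)\,Q_G(X')\}^{1/2}\le\lambda^*(G).\tag{S2}
$$

**Multiplicativity.** Tensor products of feasible families are feasible, and $Q_{G\otimes H}(X\otimes X')=Q_G(X)Q_H(X')$. This proves $\lambda^*(G\otimes H)\ge\lambda^*(G)\lambda^*(H)$.

Conversely, let $(X_{x,x'}^{a,a'})$ be feasible for $G\otimes H$, where primed indices now belong to $H$. Define block-diagonal matrices
$$
\widetilde X_x^a=\bigoplus_{y',b'}\mu_H(y')^{1/2}\ \mathbb E\Big\{\sum_{a'}\pi_H(a',b'\mid x',y')\,X_{x,x'}^{a,a'}\ \Big|\ y'\Big\}.
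$$
Then $Q_G(\widetilde X)=Q_{G\otimes H}(X)$. For fixed $x$, the family $(\sum_aX_{x,x'}^{a,a'})_{x',a'}$ is feasible for $H$, and its objective value is $\|\widetilde X_x\|_2^2$. Thus $\|\widetilde X_x\|_2^2\le\lambda^*(H)$ for every $x$. Since $Q_G$ is homogeneous of degree two, $Q_G(\widetilde X)\le\lambda^*(G)\lambda^*(H)$.

Deterministic strategies have dimension one, and all these constructions preserve diagonal matrices. The classical statements follow. $\square$

## S2 A Sampling Lemma

The next lemma lets the provers use an unnormalized state. They pay only for the weight seen by their own sub-measurements.

**Lemma 2.** *Let $T\neq0$ be a square matrix and let $(A_x^a)_a$ and $(B_y^b)_b$ be sub-measurements. Put*
$$
\alpha_x=\operatorname{tr}(TA_xT^\dagger),\qquad\beta_y=\operatorname{tr}(T^\dagger B_yT).
$$
*For every $\eta>0$ there is an entangled strategy that, for all $x,y,a,b$, answers $(a,b)$ on questions $(x,y)$ with probability at least*
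$$
(1-\eta)\,\frac{\operatorname{tr}(B_y^b\,TA_x^aT^\dagger)}{\alpha_x+\beta_y},
$$
*where $0/0=0$. If $T$ is a multiple of the identity, the state is maximally entangled. If all the matrices are diagonal, the strategy is classical.*

*Proof.* The provers share $N$ copies of $\Psi=T/\|T\|_2$. They complete their sub-measurements with an extra outcome $\perp$ and measure every copy. Each prover returns the first outcome other than $\perp$, or an arbitrary answer if there is none.

Fix $x,y$ with $\alpha_x+\beta_y>0$. Let $p$ be the probability, on one copy, that at least one outcome differs from $\perp$. Then
$$
0<p\le(\alpha_x+\beta_y)/\|T\|_2^2.
$$
The probability that both provers stop at the same copy, with outcomes $(a,b)$, is
$$
\frac{\operatorname{tr}(B_y^b\,TA_x^aT^\dagger)}{\|T\|_2^2}\cdot\frac{1-(1-p)^N}{p}.
$$
There are finitely many question pairs, so a large $N$ gives the bound. In the diagonal case, each copy can be replaced by a shared index $i$ drawn with probability $|\Psi_{ii}|^2$. $\square$

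## S3 Proof of Theorem 1

Write $\ell=\ell(G)$ and fix a nonzero feasible family $X$ of $d\times d$ matrices. We show that $Q_G(X)\le18\ell\,\omega^*(G)$.

**Step 1: The shared operator.** Let $\Theta$ be the finite set of positive eigenvalues of the matrices $X_x$. Define the finite-dimensional Hilbert space
$$
\mathcal K=\operatorname{span}\{r\mapsto e^{-\theta r}u:\ \theta\in\Theta,\ u\in\mathbb C^d\}\subset L^2((0,\infty);\mathbb C^d).
$$
Define $T:\mathcal K\to\mathcal K$ and $\Gamma:\mathcal K\to\mathbb C^d$ by
$$
Tf=-f',\qquad\Gamma f=f(0)/\sqrt2 .
$$
The eigenvalues of $T$ are the elements of $\Theta$, so $T$ is invertible. Integration by parts gives $\langle f,Tg\rangle+\langle Tf,g\rangle=\langle f(0),g(0)\rangle$. With adjoints taken in $\mathcal K$, this says
$$
\Gamma^\dagger\Gamma=\tfrac12(T+T^\dagger).
$$
Hence, for every $C\succeq0$ on $\mathcal K$,
$$
\|\Gamma C\Gamma^\dagger\|_2^2=\|C^{1/2}\Gamma^\dagger\Gamma C^{1/2}\|_2^2\le\|C^{1/2}TC^{1/2}\|_2^2=\operatorname{tr}(C\,TCT^\dagger).\tag{S3}
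$$
The inequality holds because taking the Hermitian part does not increase the $2$-norm. We write $\tau(C)=\operatorname{tr}(TCT^\dagger)$, which is a positive linear functional.

**Step 2: Alice's sub-measurements.** Define $V_x:\mathbb C^d\to\mathcal K$ by
$$
(V_xu)(r)=(2X_x)^{1/2}e^{-rX_x}u.
$$
The matrix $V_x^\dagger V_x=\int_0^\infty2X_xe^{-2rX_x}\,dr$ is the projection onto the range of $X_x$. Moreover,
$$
TV_x=V_xX_x,\qquad\Gamma V_x=X_x^{1/2}.
$$
With inverses taken on the range of $X_x$, put
$$
A_x^a=V_x\,X_x^{-1/2}X_x^aX_x^{-1/2}\,V_x^\dagger .
$$
The sum $A_x=V_xV_x^\dagger$ is a projection, so $(A_x^a)_a$ is a sub-measurement. Since $0\preceq X_x^a\preceq X_x$, the range of $X_x^a$ lies in that of $X_x$. Therefore
$$
\Gamma A_x^a\Gamma^\dagger=X_x^a,\qquad\tau(A_x)=\|V_xX_x\|_2^2=\|X_x\|_2^2\le1.
$$

Let $M_y^b=(GA)_y^b$. By the definition of the list size, $M_y\preceq\ell\,\mathbb E(A_x\mid y)$. We conclude that
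$$
\Gamma M_y^b\Gamma^\dagger=(GX)_y^b,\qquad M_y\preceq\ell I,\qquad\tau(M_y)\le\ell.\tag{S4}
$$

**Step 3: Bob's best response.** For each $y$, let
$$
v_y=\max_{(B^b)}\ \frac{\sum_b\operatorname{tr}(B^b\,TM_y^bT^\dagger)}{1+\sum_b\operatorname{tr}(B^b\,TT^\dagger)},
$$
where the maximum is over sub-measurements on $\mathcal K$. Give Bob a maximizer for each $y$ and apply Lemma 2. Since $\alpha_x\le1$, the provers win with probability at least $(1-\eta)\mathbb E_yv_y$. Thus
$$
\mathbb E_yv_y\le\omega^*(G).
$$
It remains to prove, for each $y$, that
$$
\sum_b\|\Gamma M_y^b\Gamma^\dagger\|_2^2\le18\ell\,v_y.\tag{S5}
$$
Fix $y$ and drop it from the notation. If $v=0$, then every $TM^bT^\dagger$ vanishes, so every $M^b$ vanishes and (S5) holds. Assume that $v>0$.

**Step 4: A dual certificate.** Put $C^b=T(M^b/v-I)T^\dagger$. By the definition of $v$,
$$
\max\Big\{\sum_b\operatorname{tr}(B^bC^b):\ B^b\succeq0,\ \sum_bB^b\preceq I\Big\}\le1.
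$$
This program is strictly feasible. Its dual minimizes $\operatorname{tr}W$ subject to $W\succeq0$ and $W\succeq C^b$ for all $b$. Hence such a $W$ exists with $\operatorname{tr}W\le1$. The matrix $H=T^{-1}W(T^{-1})^\dagger$ then satisfies
$$
H\succeq0,\qquad\tau(H)\le1,\qquad M^b\preceq v(I+H)\quad\text{for every }b.\tag{S6}
$$

**Step 5: Splitting.** Define
$$
S=(I+H)^{1/2},\qquad R=I-S^{-1},\qquad t=\tau(R^2)^{1/2}=\|TR\|_2,
$$
so that $0\preceq R\preceq I$. For every real $s\ge1$, the inequality $4(s-1)\le s^2$ gives
$$
(s-1)^2+8(1-1/s)^2\le s^2-1.
$$
Applying this to the spectrum of $S$ shows that $(S-I)^2+8R^2\preceq H$. Therefore
$$
0\le\tau\big((S-I)^2\big)\le1-8t^2.\tag{S7}
$$

Now put $U^b=S^{-1}M^bS^{-1}$ and $N^b=RM^bR$. By (S4), (S6) and the identity $RS=S-I$,
$$
U^b\preceq vI,\qquad N^b\preceq v(S-I)^2,\qquad\sum_bN^b=RMR\preceq\ell I.\tag{S8}
$$

For the first family, (S3) and (S8) give
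$$
\sum_b\|\Gamma U^b\Gamma^\dagger\|_2^2\le\sum_b\operatorname{tr}(U^b\,TU^bT^\dagger)\le v\sum_b\tau(U^b)=v\,\|TS^{-1}M^{1/2}\|_2^2 .
$$
By (S4),
$$
\|TS^{-1}M^{1/2}\|_2\le\|TM^{1/2}\|_2+\|TRM^{1/2}\|_2\le\sqrt\ell\,(1+t).
$$
Consequently,
$$
\sum_b\|\Gamma U^b\Gamma^\dagger\|_2^2\le\ell v(1+t)^2.\tag{S9}
$$

For the second family we bound the other occurrence of the matrix in (S3). Using (S8) and then (S7),
$$
\sum_b\|\Gamma N^b\Gamma^\dagger\|_2^2\le v\sum_b\operatorname{tr}\{N^b\,T(S-I)^2T^\dagger\}\le\ell v\,\tau\big((S-I)^2\big)\le\ell v(1-8t^2).\tag{S10}
$$

**Step 6: Recombining.** Since $S^{-1}+R=I$,
$$
\bigoplus_b\Gamma(M^b)^{1/2}=\bigoplus_b\Gamma S^{-1}(M^b)^{1/2}+\bigoplus_b\Gamma R(M^b)^{1/2}.
$$
Every matrix $Z$ satisfies $\|Z\|_4^4=\|ZZ^\dagger\|_2^2$. The triangle inequality for the Schatten $4$-norm, together with (S9) and (S10), gives
$$
\Big(\sum_b\|\Gamma M^b\Gamma^\dagger\|_2^2\Big)^{1/4}\le(\ell v)^{1/4}\big\{(1+t)^{1/2}+(1-8t^2)^{1/4}\big\}.
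$$
By concavity, the expression in braces is at most $2+t/2-2t^2\le65/32$. Since $(65/32)^4<18$, this proves (S5). Averaging over $y$ and using (S4) gives $Q_G(X)\le18\ell\,\omega^*(G)$. $\square$

## S4 Proof of Theorem 3

Lemma 1 gives
$$
\omega^*\big((G^{\rm sym})^{\otimes n}\big)\le\lambda^*(G^{\otimes n})=\lambda^*(G)^n,
$$
and likewise in the classical case. We prove matching lower bounds.

**Reduction to one eigenvalue.** Fix a feasible $X$ with $q=Q_G(X)>0$. Let $D$ be the number of distinct positive eigenvalues among all the $X_x$. Write $F=G^{\otimes n}$ and $Y=X^{\otimes n}$, so that $Y$ is feasible and $Q_F(Y)=q^n$. In this step and the next, $x$ and $a$ denote questions and answers of $F$.

The positive eigenvalues of all the $Y_x$ lie in a single set $\Theta_n$ of size at most $L=(n+1)^D$. For $\theta\in\Theta_n$, let $P_{x,\theta}$ be the corresponding eigenprojection of $Y_x$, which may be zero. Define a family $Y(\theta)$ by
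$$
Y(\theta)_x^a=P_{x,\theta}\,Y_x^a\,P_{x,\theta}.
$$
The matrix $Y_x^a$ vanishes on the kernel of $Y_x$. For every vector $u$, Cauchy–Schwarz therefore gives
$$
\langle u,Y_x^au\rangle=\Big\|\sum_\theta(Y_x^a)^{1/2}P_{x,\theta}u\Big\|^2\le L\sum_\theta\langle u,Y(\theta)_x^au\rangle .
$$
That is, $Y_x^a\preceq L\sum_\theta Y(\theta)_x^a$. The map $Q_F^{1/2}$ is a seminorm, and by (S1) it is monotone on positive semidefinite families. Hence
$$
q^{n/2}\le L\sum_\theta Q_F\big(Y(\theta)\big)^{1/2},
$$
and some $\theta$ satisfies $Q_F(Y(\theta))\ge q^n/L^4$.

**The strategy.** For this $\theta$, the matrices $A_x^a=Y(\theta)_x^a/\theta$ form a sub-measurement with sum $P_{x,\theta}$. Let both provers use it in Lemma 2, with $T=\theta I$. The weights in that lemma satisfy
$$
\theta^2\operatorname{tr}P_{x,\theta}\le\|Y_x\|_2^2\le1.
$$
So the answers $(a,a')$ have probability at least $\tfrac12(1-\eta)\operatorname{tr}\{Y(\theta)_x^a\,Y(\theta)_{x'}^{a'}\}$. Summing as in (S2) and letting $\eta\to0$ gives
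$$
\omega^*(F^{\rm sym})\ge\tfrac12Q_F\big(Y(\theta)\big)\ge\tfrac12(n+1)^{-4D}q^n.\tag{S11}
$$
The states used are maximally entangled. If $X$ is diagonal, the strategies are classical and (S11) holds for $\omega$. Taking $n$th roots, and then the supremum over $X$, proves both formulas for the rate.

**The classical program.** For a diagonal family, $Q_G(X)$ and $\|X_x\|_2^2$ are sums over the diagonal positions. Consider one position, with scalar entries $h_x^a\ge0$, and put $f(x)=\sum_ah_x^a$. Choose $\sigma(x)=a$ with probability $h_x^a/f(x)$, or arbitrarily if $f(x)=0$.

The family $f(x)\mathbf 1\{\sigma(x)=a\}$ has mean $h$ and objective value $f^\top K_\sigma f$. Since $Q_G$ is convex, some $\sigma$ satisfies $f^\top K_\sigma f\ge Q_G(h)$. Adding the matrices $ff^\top$ over the positions that select the same $\sigma$ shows that
$$
\lambda(G)\le\max\Big\{\sum_\sigma\operatorname{tr}(K_\sigma Z_\sigma):\ Z_\sigma\succeq0,\ \sum_\sigma Z_\sigma(x,x)\le1\text{ for all }x\Big\},\tag{S12}
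$$
where the $Z_\sigma$ are real symmetric. The maximum exists by compactness.

Conversely, write each optimal $Z_\sigma$ as a finite sum of matrices $ff^\top$. The entries of $K_\sigma$ are nonnegative, so replacing $f$ by $|f|$ does not decrease the objective or change the constraints. Give each such vector its own diagonal position, with entries $|f(x)|\mathbf 1\{\sigma(x)=a\}$. This produces a feasible diagonal family.

Thus (S12) is an equality and $\lambda(G)$ is attained. Using an optimal family in (S11) proves (2).

Finally, the program in (S12) is strictly feasible and its dual is (1). The dual constraint $\nu\ge0$ is automatic because $K_\sigma$ has a nonnegative diagonal. $\square$

## S5 Proof of Corollary 2

For a two-coloring $\sigma$ of the $m$-cycle, let $E_\sigma$ be the adjacency matrix of the properly colored edges. Then
$$
K_\sigma=\frac1m\Big(\frac12I+\frac14E_\sigma\Big).
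$$
Since $m$ is odd, some edge is not properly colored. The properly colored edges therefore form a subgraph of a path on $m$ vertices, so the largest eigenvalue of $E_\sigma$ is at most $2\cos\{\pi/(m+1)\}$. Put
$$
c=\frac12+\frac12\cos\frac{\pi}{m+1}=\cos^2\frac{\pi}{2m+2}.
$$
The constant vector $\nu=c/m$ is feasible in (1), so $\omega_\infty(O_m)\le c$.

For the reverse inequality, fix $j\in\mathbb Z_m$ and let $\sigma_j$ color the path $j+1,\ldots,j+m$ alternately. Define
$$
f_j(j+i)=\sqrt{\frac{2}{m+1}}\,\sin\frac{\pi i}{m+1},\qquad i=1,\ldots,m.
$$
This is a unit eigenvector of $K_{\sigma_j}$ with eigenvalue $c/m$. Also, $\sum_jf_j(x)^2=1$ for every $x$. The choice $Z_{\sigma_j}=f_jf_j^\top$, with all other $Z_\sigma$ zero, is therefore feasible in (S12) and has value $c$. Theorem 3 gives $\omega_\infty(O_m)\ge c$. $\square$
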